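# Totally geodesic cycles in arithmetic hyperbolic manifolds and products of theta forms

Claude

*Autonomous unpublished manuscript*

## Introduction

### A question on geodesic cycles

Let $F$ be a totally real number field with a distinguished real place $w_0$. We consider two families of algebraic groups $G$ over $F$.

*Unitary groups.* Let $E/F$ be a totally imaginary quadratic extension. Let $V$ be a hermitian space over $E$, of signature $(n,1)$ at $w_0$ and definite at the other real places. The symmetric space of $G=SU(V)$ is the complex hyperbolic space $\mathbb H^n_{\mathbb C}$.

*Orthogonal groups.* Let $D$ be a quaternion algebra over $F$, split at every real place. Let $W$ be a symplectic $F$-space of dimension $2(n+1)$ which is a left $D$-module, with $\langle dx,y\rangle=\langle x,\bar dy\rangle$. At a real place $w$ we have $W_w=U_w\otimes\mathbb R^2$, where $U_w$ is a quadratic space and $D$ acts on the symplectic plane $\mathbb R^2$. We assume that $U_{w_0}$ has signature $(n,1)$ and that the other $U_w$ are positive definite. We then call $(F,D,W)$ an *orthogonal datum of dimension $n$*.

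Its group $G=H_W$ is the identity component of the centralizer of $D$ in $Sp(W)$. Thus $G(F_w)=SO(U_w)$, and the symmetric space is the real hyperbolic space $\mathbb H^n$. If $D=M_2(F)$, then $G$ is the group of a quadratic form; this is the *standard* case. Otherwise $n$ is odd and $G$ is the group of a skew-hermitian form over $D$; this is the *quaternionic* case.

In either family write $X$ for the symmetric space, and assume $n\ge2$. A *classical hyperbolic manifold* is a quotient $M=\Gamma\backslash X$, where $\Gamma\subset G(F)$ is a torsion-free arithmetic subgroup lying in the identity component of $G(F\otimes\mathbb R)$. Its *congruence covers* are given by the subgroups $\Gamma\cap K$, with $K\subset G(\mathbb A_f)$ compact open. Up to commensurability we obtain all ball quotients of the simplest type, and all arithmetic real hyperbolic manifolds of dimension $n\ne3,7$ (see [13]).

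A *closed totally geodesic submanifold* of $M$ is a compact quotient $Y=\Lambda\backslash X_Y$, where $X_Y\subset X$ is totally geodesic and $\Lambda$ is its stabilizer in $\Gamma$. It is immersed in $M$. Its *lifts* to a finite cover are the submanifolds defined by the subspaces $\gamma X_Y$, $\gamma\in\Gamma$.

**Question A.** *Does $Y$ have an orientable lift, in some finite cover, whose rational homology class is non-zero?*

The problem originates in the work of Millson [14] and of Millson and Raghunathan [15], continued by Rohlfs and Schwermer [19]. These authors intersect $Y$ with a totally geodesic cycle of complementary dimension. For standard real hyperbolic manifolds, Bergeron, Haglund and Wise [4] proved more: $\Lambda$ is a virtual retract of $\Gamma$. A second method, due to Bergeron [2], rests on a spectral gap for differential forms, which was established by Bergeron and Clozel [3]. It requires the dimension of $Y$ to be at least about half that of $M$.

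Below the middle dimension a complementary cycle is often unavailable. In the quaternionic case, $M$ and the submanifolds cut out by submodules of $W$ all have odd dimension. In $\mathbb H^n_{\mathbb C}$, there is no totally geodesic subspace of odd codimension $k<n$. To our knowledge Question A has remained open in both situations.

### Description of the results

We answer the question for submanifolds of every dimension $k\geq2$.

**Theorem 1.** *Let $M$ be a classical hyperbolic manifold, real or complex, and let $Y$ be a closed totally geodesic submanifold of dimension $k\ge2$. There are a congruence cover $M'$ of $M$ and an orientable lift $Y'$ of $Y$ such that $[Y']\neq0$ in $H_k(M';\mathbb Q)$.*

A totally geodesic subspace of $\mathbb H^n_{\mathbb C}$ is complex or totally real [7]. Complex submanifolds are detected by powers of the Kähler form. We call $Y$ *real* if it is totally real, or if $M$ is real hyperbolic. Real submanifolds turn out to be detected by products of classes of degree one.

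**Theorem 2.** *If $Y$ is real, then $M'$ and $Y'$ can be chosen so that some continuous map $M'\to(S^1)^k$ has non-zero degree on $Y'$.*

In particular $H_j(Y';\mathbb Q)\to H_j(M';\mathbb Q)$ has rank at least $\binom kj$ for every $j$. The case $Y=M$ gives the following.

**Corollary 3.** *Every closed classical real hyperbolic $n$-manifold has a congruence cover that maps to $(S^1)^n$ with non-zero degree. Hence every closed arithmetic real hyperbolic manifold of dimension $n\neq3,7$ has a finite cover with this property.*

In the quaternionic case, the existence of one non-zero class of degree one is the theorem of Li and Millson [13] and of Raghunathan and Venkataramana [18]; see also Li [12]. The corollary produces $n$ such classes with non-zero product. Its first assertion cannot extend to congruence manifolds of triality type, whose first Betti number vanishes [3].

**Theorem 4.** *Suppose that $M$ is compact, that $Y$ is real and that $2\le k<\dim_{\mathbb R}M$. As $M'$ ranges over the congruence covers of $M$, the dimension of the subspace of $H_k(M';\mathbb Q)$ spanned by the lifts of $Y$ is unbounded.*

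Closed geodesics are not treated here, since the proofs use the semisimplicity of $SO(k,1)$.

The classes of degree one are the theta forms of Kazhdan [8], Shimura [20] and Borel and Wallach [5, Ch. VIII]. As in [18], we restrict them from a ball quotient to a real hyperbolic manifold. Products of these forms were used for another purpose by Stover and Toledo [21].

Part I shows that the product of $k$ suitable theta forms has non-zero integral over a classical real $k$-manifold. We unfold a Fourier coefficient in the manner of Kudla and Millson [10]. When $D$ is split, this leaves a Gaussian integral. When $D$ is a division algebra, it leaves a period over a torus, twisted by a character of the spinor norm. Section 2 proves that this period can be made non-zero. Part II shows that every real $Y$ comes from an orthogonal datum compatible with the ambient theta forms, and deduces the theorems.

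We write $[B]=B(F)\backslash B(\mathbb A)$ and $B_\infty=B(F\otimes\mathbb R)$ for an algebraic group $B$, and $B_\infty^0$ for the identity component. For strong approximation, and for the density of $B(F)$ in $B_\infty$ when $B$ is connected, we refer to [17, Ch. 7].

# Part I. Theta series

## 1. Reminders on the Weil representation

### 1.1. Splittings

Let $W$ be a symplectic space over $F$. We also regard it as a symplectic space over $\mathbb Q$ by means of the trace, and we fix a non-trivial character of $\mathbb A_{\mathbb Q}/\mathbb Q$. Let
$$\omega_W=\omega_{W,\infty}\otimes\omega_{W,f}$$
be the space of smooth vectors of the corresponding irreducible unitary representation $\rho$ of the adelic Heisenberg group. Let $\Theta=\Theta_W$ be the theta functional [23]. If $W=Z\oplus Z^*$ is a sum of Lagrangians, then $\omega_W$ is the Schwartz–Bruhat space $\mathcal S(Z(\mathbb A))$, and $\Theta$ is summation over $Z$.

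An element $g\in Sp(W)(\mathbb A)$ acts on $\omega_W$ by a unitary operator $\tilde g$, defined up to a scalar, which we call a *lift* of $g$. A rational element has a unique lift preserving $\Theta$. Commuting elements have commuting lifts [16, Ch. 2, II.5]. Orthogonal sums correspond to tensor products, completed at infinity. The space $W^-$ with the opposite form corresponds to the complex conjugate representation.

**Lemma 1.1.** *If $v\in\omega_{W,\infty}$ is non-zero, then $\Theta(v\otimes f)\ne0$ for some $f\in\omega_{W,f}$.*

*Proof.* Choose $x\in Z$ with $v(x)\neq0$. Take for $f$ the characteristic function of a sufficiently small compact open neighbourhood of $x$ in $Z(\mathbb A_f)$. ∎

A *splitting* of an algebraic subgroup $B\subset Sp(W)$ is a smooth action of $B(\mathbb A)$ by lifts under which $B(F)$ preserves $\Theta$. Unitary groups of hermitian spaces admit splittings [6, Prop. 3.1.1].

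**Lemma 1.2.** *Suppose that $B$ is semisimple and simply connected, and that no $F$-simple factor of $B$ is compact at infinity. Then $B$ has at most one splitting.*

*Proof.* Two splittings differ by a character of $B(\mathbb A)$ that is trivial on $B(F)$. It is also trivial on the connected semisimple group $B_\infty$, and $B(F)B_\infty$ is dense. ∎

A special unitary group which is non-compact at infinity therefore has a canonical splitting. By uniqueness, these splittings are compatible with inclusions, orthogonal sums and complex conjugation.

### 1.2. Theta forms on real hyperbolic space

Let $(F,D,W)$ be an orthogonal datum of dimension $k$, and put $H=H_W$. Choose a totally imaginary quadratic extension $E=F(\delta)\subset D$, with $\bar\delta=-\delta$. There is a unique $E$-hermitian form $h$ on $W$ such that $\langle x,y\rangle=\mathrm{Tr}_{E/F}(\delta h(x,y))$. At a real place, $W_w=U_w\otimes\mathbb C$, and $h$ is a real multiple of the hermitian extension of the form on $U_w$. Consequently
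$$H\subset SU(W),\qquad \mathbb H^k\subset\mathbb H^k_{\mathbb C}, \tag{1.1}$$
and the second inclusion is totally real. We let $H(\mathbb A)$ act on $\omega_W$ through the canonical splitting of $SU(W)$.

At each real place choose a symplectic basis of the factor $\mathbb R^2$. This identifies $\omega_{W,\infty}$ with $\mathcal S(U_\infty)$, where $U_\infty=\prod_{w\mid\infty}U_w$. If $k\geq2$, the group $H^0_\infty$ has no non-trivial character, so it acts by linear substitutions.

Realize $\mathbb H^k$ as one sheet of $\{z\in U_{w_0}:(z,z)=-1\}$. The Kudla–Millson form
$$\kappa(x)=\exp\Big(-\pi\sum_{w\mid\infty}(x_w,x_w)-2\pi(x_{w_0},z)^2\Big)\,d(x_{w_0},z) \tag{1.2}$$
is a closed $H_\infty^0$-equivariant $1$-form on $\mathbb H^k$ with values in $\mathcal S(U_\infty)$. For $f\in\omega_{W,f}$ we obtain a closed $1$-form
$$\theta(f)=\Theta(\kappa\otimes f),$$
invariant under a congruence subgroup of $H$.

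## 2. A period over a torus

In this section $(F,D,W)$ is an orthogonal datum of dimension $1$, and $D$ is a division algebra. We may write $W=D$ and $\langle x,y\rangle=\mathrm{Trd}(x\mathbf i\bar y)$, where $\mathbf i$ is a pure quaternion. Put $L=F(\mathbf i)$ and $\Delta=\mathbf i^2$.

The group $T=H_W$ is the norm one torus of $L$, acting by right multiplication. The field $L$ is split at $w_0$ and complex at the other real places. By Hilbert's Theorem 90, every local or adelic point of $T$ has the form $y/\bar y$. We put
$$\nu(y/\bar y)=N_{L/F}(y)\quad\text{modulo squares}.$$

Let $o\in\mathbb H^1$, and let $v\in\omega_{W,\infty}$ be the value of $\kappa$ on a unit tangent vector at $o$.

**Proposition 2.1.** *Assume that $\langle tv,v\rangle>0$ for all $t\in T_\infty^0$. There are a character $\eta$ of $\mathbb A^\times/F^\times$ with $\eta^2=1$ and a vector $f\in\omega_{W,f}$ such that*
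$$\int_{[T]}\eta(\nu(t))\,\Theta\big(t(v\otimes f)\big)\,dt\neq0 .$$

The argument is a small case of the Rallis inner product method; see [12] and [24] for the general theory. We give it in full, using only Eisenstein series on $GL_2$.

### 2.1. Doubling

For $\varphi,\varphi'\in\omega_W$ put $\Psi_{\varphi,\varphi'}(x)=\langle\rho(x)\varphi,\varphi'\rangle$. This identifies $\omega_{W\oplus W^-}$ with the model $\mathcal S(D(\mathbb A))$ attached to the diagonal and antidiagonal Lagrangians. Poisson summation gives
$$\Theta(\varphi)\overline{\Theta(\varphi')}=\sum_{x\in D}\Psi_{\varphi,\varphi'}(x). \tag{2.1}$$

The coordinates $p=x-y$, $q=(x+y)\mathbf i$ identify $W\oplus W^-$ with $D\otimes F^2$, where $D$ carries a multiple of its norm form. Hence $SL_2(\mathbb A)$ acts on $\mathcal S(D(\mathbb A))$ by the usual Weil representation $r$ of this quaternary quadratic space.

For $t=a+b\mathbf i\in T$, the map $(x,y)\mapsto(xt,yt^{-1})$ is
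$$(p,q)\longmapsto(ap+bq,\ b\Delta p+aq).$$
We denote this matrix by $\iota(t)$. The same formula embeds $L^\times$ in $GL_2(F)$. We have
$$\Psi_{t\varphi,\,t^{-1}\varphi'}=r(\iota(t))\Psi_{\varphi,\varphi'}\qquad(t\in T(\mathbb A)). \tag{2.2}$$
No scalar appears in (2.2). Indeed, by Lemma 1.2, the splittings of $SL_2$ and of $SU(W)\times SU(W^-)$ are both restrictions of that of $SU(W\oplus W^-)$.

Let $D^1$ be the group of quaternions of norm one, acting on the left, and give $[D^1]$ volume one. Put
$$I(g,\Psi)=\int_{[D^1]}\sum_{x\in D}(r(g)\Psi)(d^{-1}x)\,dd\qquad(g\in SL_2(\mathbb A)).$$
Grouping the vectors $x$ by their norm, we see that $I(1,\Psi)$ is the sum of $\Psi(0)$ and of invariant integrals of $\Psi$ over the adelic quadrics $\mathrm{Nrd}(x)=a$. Each term is invariant under $O(D)(\mathbb A)$. Thus $I(g,\Psi)$ is also the theta integral over $[O(D)]$.

In particular $I(1,\Psi_{\varphi,\varphi'})$ does not change when the same element of $T(\mathbb A)$ is applied to $\varphi$ and $\varphi'$. With (2.1) and (2.2) this gives
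$$I(\iota(t),\Psi_{\varphi,\varphi'})=\int_{[D^1]}\Theta(t^2\tilde d\varphi)\,\overline{\Theta(\tilde d\varphi')}\,dd. \tag{2.3}$$

### 2.2. Eisenstein series

Let $\mathcal I(s)=\bigotimes_w\mathcal I_w(s)$ be the space of smooth functions on $PGL_2(\mathbb A)$ such that
$$\phi\left(\begin{pmatrix}a&*\\0&d\end{pmatrix}g\right)=|a/d|^s\phi(g).$$
Such a function is determined by its restriction to $SL_2(\mathbb A)$. For $\Psi\in\mathcal S(D(\mathbb A))$, the function $\phi_\Psi(g)=(r(g)\Psi)(0)$ belongs to $\mathcal I(1)$.

The space $\mathcal I_w(1)$ is that of smooth densities on $\mathbb P^1(F_w)$, so it has an invariant integral $\lambda_w$. For $w$ finite, the kernel of $\lambda_w$ is the Steinberg representation $\mathrm{St}_w$. It is the only non-zero proper $SL_2(F_w)$-submodule. The local sections $\phi_{\Psi_w}$ form a non-zero submodule, which therefore contains $\mathrm{St}_w$. For almost all $w$ this submodule contains the spherical vector, and so equals $\mathcal I_w(1)$.

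Let $S$ be a set of at least two finite places, finite and containing those at which any of our data ramify. Put $\phi_\infty=\phi_{\Psi_{v,v}}$ and
$$\mathcal R_S=\phi_\infty\otimes\bigotimes_{w\in S}\mathrm{St}_w\otimes\bigotimes_{w\notin S,\ w\nmid\infty}\mathcal I_w(1).$$
This space is stable under $PGL_2(\mathbb A_f)$. Each of its elements is a finite sum of sections $\phi_\Psi$ with $\Psi=\Psi_{v\otimes f,\,v\otimes f'}$.

The Eisenstein series $\sum_{\gamma\in\mathbb P^1(F)}\phi_s(\gamma g)$ of a holomorphic family $\phi_s$ has at most a simple pole at $s=1$. The residue is proportional to $(\otimes_w\lambda_w)(\phi_1)$. For a factorizable family with $\phi_1\in\mathcal R_S$ there is therefore no pole.

Moreover, the value at $s=1$ depends only on $\phi_1$. Indeed, two such families with the same $\phi_1$ differ by $(s-1)\phi'_s$, where $\phi'_1$ is a sum of tensors each of which still has a Steinberg factor. We thus obtain a $PGL_2(\mathbb A_f)$-equivariant map $\phi\mapsto\mathcal E(\cdot,\phi)$ on $\mathcal R_S$.

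The Siegel–Weil formula for anisotropic quadratic spaces, due to Kudla and Rallis [11], states in our case that
$$I(g,\Psi)=\mathcal E(g,\phi_\Psi)\qquad(g\in SL_2(\mathbb A)). \tag{2.4}$$
Its finiteness condition at infinity is satisfied: $v\otimes\bar v$ lies in a Fock space, and is finite under a maximal compact subgroup of $SL_2(F\otimes\mathbb R)$.

### 2.3. Proof of Proposition 2.1

We first show that
$$\int_{[T]}\Theta\big(t^2(v\otimes f)\big)\,dt\ne0\quad\text{for some }f. \tag{2.5}$$

Suppose that this fails. The vectors $v'\in\omega_{W,\infty}$ for which the integral vanishes for every $f$ form a closed subspace. It is stable under the lifts of $D^1(F)$, hence under those of $D^1_\infty$. So $\int_{[T]}\Theta(t^2\tilde d(v\otimes f))\,dt=0$ for all $d\in D^1(\mathbb A)$ and all $f$. By (2.3) and (2.4),
$$\int_{[T]}\mathcal E(\iota(t),\phi)\,dt=0\qquad(\phi\in\mathcal R_S). \tag{2.6}$$

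Let $T'$ be the torus $L^\times/F^\times$, embedded in $PGL_2$ by $\iota$. Consider the function
$$y\longmapsto\int_{[T]}\mathcal E(\iota(t)y,\phi)\,dt$$
on $[T']$. By (2.6) and equivariance it vanishes on $T'(\mathbb A_f)$. It is invariant under $\iota(T_\infty)$, which is the identity component of $T'_\infty$. Since $T'(F)$ is dense in $T'_\infty$, the function is zero.

If $\eta^2=1$, the character $\chi=\eta\circ N_{L/F}$ of $[T']$ is trivial on $\iota(T(\mathbb A))$. We conclude that
$$\int_{[T']}\mathcal E(y,\phi)\chi(y)\,dy=0 \tag{2.7}$$
for every such $\eta$, every admissible $S$ and every $\phi\in\mathcal R_S$.

We now compute this integral by Hecke's method. The group $T'(F)$ acts simply transitively on $\mathbb P^1(F)$. If $\chi$ is unramified outside $S$ and $\phi_s$ is spherical there, unfolding gives
$$\int_{[T']}\mathcal E(y,\phi_s)\chi(y)\,dy=c\,\frac{L^S(s,\chi)}{\zeta_F^S(2s)}\,Z_\infty(s)\prod_{w\in S}Z_w(s),\qquad c>0. \tag{2.8}$$
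Here $L^S(s,\chi)$ is the partial Hecke $L$-function over $L$, and
$$Z_w(s)=\int_{T'(F_w)}\phi_{w,s}(y)\chi_w(y)\,dy .$$
The local integrals converge for $\operatorname{Re}s>0$. We choose the data so that no factor of (2.8) vanishes at $s=1$.

*At infinity*, (2.2) gives $\phi_\infty(\iota(t))=\langle t^2v,v\rangle>0$. Hence $\phi_\infty$ is positive on the identity component of $T'_\infty$, which has index two. The values of $Z_\infty(1)$ for $\eta_{w_0}=1$ and for $\eta_{w_0}=\mathrm{sgn}$ therefore have a positive sum. We choose $\eta_{w_0}$ so that $Z_\infty(1)\neq0$.

*At a place $w\in S$*, the group $F_w^\times$ has at least four characters of order dividing two. At most two of them are trivial on the norms from $L_w$. By weak approximation we can therefore choose $\eta$, with the prescribed component at $w_0$, so that $\chi_w\ne1$ for all $w\in S$. We then add to $S$ the places where $\eta$ ramifies. There too $\chi_w\neq1$, because $L/F$ is unramified at these places.

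The group $T'(F_w)$ has a free open orbit of full measure in $\mathbb P^1(F_w)$. So $\lambda_w$ is integration over $T'(F_w)$, and every element of $C_c^\infty(T'(F_w))$ is the restriction of a vector of $\mathcal I_w(1)$. Since $\chi_w\neq1$, some such function has integral zero and non-zero integral against $\chi_w$. It defines $\phi_w\in\mathrm{St}_w$ with $Z_w(1)\neq0$.

Finally, $\chi$ is a non-trivial Hecke character of finite order, so $L^S(1,\chi)$ is finite and non-zero. Thus (2.8) contradicts (2.7), and (2.5) is proved.

By Fourier analysis on the compact group $[T]/[T]^2$, there is now a character $\xi$ of $[T]$, with $\xi^2=1$, such that $\int_{[T]}\xi(t)\Theta(t(v\otimes f))\,dt\ne0$. The Hecke character $y\mapsto\xi(y/\bar y)$ of $L$ is Galois invariant, since $\xi=\xi^{-1}$. It is therefore of the form $\eta\circ N_{L/F}$. It is trivial on $\mathbb A^\times$, so $\eta^2=1$, and $\xi=\eta\circ\nu$. ∎

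## 3. Products of theta forms

Let $(F,D,W)$ be an orthogonal datum of dimension $k\geq2$, and assume that $H=H_W$ is anisotropic. Orient $\mathbb H^k$. A $k$-form $b\cdot\mathrm{vol}$ invariant under an arithmetic subgroup of $H^0_\infty$ has a *mean*, namely the average of $b$ on the compact quotient. The mean does not depend on the subgroup.

**Theorem 3.1.** *There are $f_1,\dots,f_k\in\omega_{W,f}$ such that $\theta(f_1)\wedge\dots\wedge\theta(f_k)$ has non-zero mean.*

### 3.1. Reductions

Put $\mathbf W=W^k$, with the diagonal action of $H$. For $v\in\omega_{\mathbf W,\infty}$ and $f\in\omega_{\mathbf W,f}$, let $P(v,f)$ be the mean of the automorphic function $h\mapsto\Theta(hv\otimes f)$ on $H^0_\infty$. We call $v$ *null* if $P(v,f)=0$ for all $f$.

A *frame* is a family of $H(F_w)$-equivariant symplectic isomorphisms $\mathbf W_w\simeq U_w\otimes\mathbb R^{2k}$, one for each real place. It identifies $\omega_{\mathbf W,\infty}$ with $\mathcal S(U_\infty^k)$, up to a scalar. Put
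$$\kappa^k(x_1,\dots,x_k)=\kappa(x_1)\wedge\dots\wedge\kappa(x_k).$$
Fix $o\in\mathbb H^k$. There is a vector $v$, depending on the frame, such that the value of $\kappa^k$ at $ho$ is $(hv)\,\mathrm{vol}$ for all $h\in H^0_\infty$.

We have $\omega_{\mathbf W,f}=\omega_{W,f}^{\otimes k}$. So Theorem 3.1 says exactly that $v$ is not null, for the frame given by §1.2.

**Lemma 3.2.** *If $v$ is null for one frame, it is null for every frame.*

*Proof.* Let $H'=\{g\in M_k(D):{}^t\bar gg=1\}$. This connected subgroup of $Sp(\mathbf W)$ commutes with $H$. At a real place it is the full centralizer $Sp_{2k}(\mathbb R)$ of $H(F_w)$. Hence two frames differ by an element of $H'_\infty$.

The null vectors form a closed subspace. It is stable under the lifts of $H'(F)$, since these commute with $H$ and can be chosen to preserve $\Theta$. By density it is stable under the lifts of $H'_\infty$. ∎

We assume from now on that $v$ is null, and seek a contradiction.

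Suppose we are given an $H$-stable decomposition $\mathbf W=(Z\oplus Z^*)\perp W'$, where $Z$ and $Z^*$ are isotropic and $W'$ is $0$ or $W$. Elements of $\omega_{\mathbf W}$ are then Schwartz functions on $Z(\mathbb A)$ with values in $\omega_{W'}$, and
$$\Theta(\varphi)=\sum_{x\in Z}\Theta_{W'}(\varphi(x)).$$
We use the splitting $(h\varphi)(x)=h\big(\varphi(h^{-1}x)\big)$. On the semisimple group $H_\infty^0$ it agrees with the action used so far.

**Lemma 3.3.** *Let $\mu:Z\to F^N$ be an $H$-invariant polynomial map, and let $\mathcal X$ be its fibre through $x_0\in Z$. Suppose that $H$ is transitive on $\mathcal X$, that $H(F)$ is transitive on $\mathcal X(F)$, and that the stabilizer $T$ of $x_0$ is a torus, possibly trivial. Then, for every character $\chi$ of $H(\mathbb A)$ of finite order and trivial on $H(F)$, and every $f'\in\omega_{W',f}$,*
$$\int_{T_\infty\backslash H_\infty}\chi(h)\int_{[T]}\chi(t)\,\Theta_{W'}\Big(t\big((hv)(x_0)\otimes f'\big)\Big)\,dt\,dh=0. \tag{3.1}$$

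*Proof.* We have $H(\mathbb A)=H(F)H^0_\infty H(\mathbb A_f)$. The integral
$$\int_{[H]}\chi(h)\,\Theta(h(v\otimes f))\,dh$$
is therefore a finite linear combination of means $P(v,h_if)$ with $h_i\in H(\mathbb A_f)$. It vanishes for every $f$.

Multiply $f$ by the characteristic function of the $H(\mathbb A_f)$-invariant set
$$\{x\in Z(\mathbb A_f):\ \mu(x)-\mu(x_0)\in j!\,\widehat{\mathcal O}_F^{\,N}\},$$
and let $j\to\infty$. The theta series converges absolutely and uniformly on the compact space $[H]$. In the limit, only the terms $x\in\mathcal X(F)$ remain. Unfolding them gives
$$\int_{T(\mathbb A)\backslash H(\mathbb A)}\chi(h)\int_{[T]}\chi(t)\,\Theta_{W'}\big((th(v\otimes f))(x_0)\big)\,dt\,dh=0 .$$

Let $K\subset H(\mathbb A_f)$ be a compact open subgroup which fixes $f'$ and on which $\chi$ is trivial. The orbit map $H\to\mathcal X$ is smooth with connected fibres, so $Kx_0$ is compact and open in $\mathcal X(\mathbb A_f)$. Take $f=f_Z\otimes f'$, where $f_Z\in\mathcal S(Z(\mathbb A_f))$ restricts on $\mathcal X(\mathbb A_f)$ to the characteristic function of $Kx_0$. The finite part of $h$ is then confined to $T(\mathbb A_f)K$, and the last integral is a positive multiple of (3.1). ∎

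The characters we use are $\chi=\eta\circ\nu$, with $\eta^2=1$. Here
$$\nu:H(F_w)\to H^1(F_w,\mu_2)=F_w^\times/F_w^{\times2}$$
is the spinor norm, that is, the coboundary map of the spin covering.

### 3.2. The case $D=M_2(F)$

Here $W=U\otimes F^2$ and $H=SO(U)$. After scaling $U$ by an element of $F^\times$, its real completions are the spaces $U_w$. We take $Z=U^k$, $W'=0$, and the frame given by this rational structure.

Let $\mu$ be the Gram matrix. Let $x_0=(x_1,\dots,x_k)$ span a $k$-dimensional subspace that is positive definite at $w_0$. By Witt's theorem Lemma 3.3 applies, with $T=1$. It gives
$$\int_{H_\infty}\chi(h)\,v(h^{-1}x_0)\,dh=0 .$$

Choose $\eta$ with $\eta_{w_0}=\mathrm{sgn}$. Then $\chi$ restricts to the non-trivial character of $H_\infty/H^0_\infty$. Let $\epsilon\in H(F_{w_0})$ change the signs of $o$ and of one unit vector orthogonal to $o$, and fix their orthogonal complement. Then $\chi(\epsilon)=-1$, and $\epsilon v=-v$ by (1.2). The two components of $H_\infty$ contribute equally, so
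$$\int_{\mathbb H^k}\kappa^k(x_0)=0 .$$

But $z\mapsto((x_i,z))_{i}$ is a diffeomorphism from $\mathbb H^k$ to $\mathbb R^k$. By (1.2), $\kappa^k(x_0)$ is a positive multiple of the pullback of $e^{-2\pi|y|^2}dy$. Its integral is not zero, which is a contradiction.

### 3.3. The case $D\neq M_2(F)$

Now $W$ has rank $m\geq2$ over $D$, and $k=2m-1$.

Since $D$ is split at all real places, the Hasse–Schilling norm theorem provides $d\in D$ with $\mathrm{Nrd}(d)=-1$. Multiplication by $d$ is an $H$-equivariant isometry $W\simeq W^-$. Therefore
$$\mathbf W\simeq(W\oplus W^-)^{m-1}\perp W=(Z\oplus Z^*)\perp W,$$
where $Z\simeq W^{m-1}$ is the diagonal and $Z^*$ is the antidiagonal. We choose a frame adapted to this decomposition. Then $Z_w=U_w^{k-1}$ and $\kappa^k=\kappa^{k-1}\wedge\kappa$.

By density, we can choose $x_0=(x_1,\dots,x_{m-1})\in Z$ whose $k-1$ components in $U_{w_0}$ form a basis of a positive definite subspace $U_2$. Let $W_2$ be the $D$-span of the $x_i$, and let $W_1=W_2^\perp$. Then $(F,D,W_1)$ is an orthogonal datum of dimension $1$. Its quadratic space $U_1=U_2^\perp$ at $w_0$ has signature $(1,1)$.

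Let $\mu(x)$ consist of the numbers $\langle dx_i,x_j\rangle$, with $d$ running over a basis of $D$. This amounts to the Gram matrix for the skew-hermitian form on $W$. By Witt's theorem, $H$ is transitive on the fibre $\mathcal X$, and the rational isometries of $W$ are transitive on $\mathcal X(F)$. Since $D$ is a division algebra, these isometries have reduced norm one [9, §2.6], so they belong to $H(F)$. The stabilizer of $x_0$ is the torus $T=H_{W_1}$ of Section 2. Thus Lemma 3.3 applies.

For $f'\in\omega_{W,f}$ consider the $1$-form
$$\beta=\int_{[T]}\chi(t)\,\Theta_W\big(t(\kappa\otimes f')\big)\,dt$$
on $\mathbb H^k$. It is closed, and it is invariant under the group $A=SO^0(U_1)$ of translations along the geodesic $\mathbb H^k\cap U_1$. The group $T_\infty$ meets both components of $H_\infty$. So (3.1) says that the $A$-invariant form $\kappa^{k-1}(x_0)\wedge\beta$ has integral zero modulo $A$.

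We compute this integral. Parametrize the geodesic by arc length as $z(\tau)$, and write the points of $\mathbb H^k$ as
$$z=u+\sqrt{1+|u|^2}\;z(\tau),\qquad u\in U_2,\ \tau\in\mathbb R .$$
The group $A$ translates $\tau$. Since $\beta$ is closed and $A$-invariant, Cartan's formula shows that $b=\beta(\partial_\tau)$ is constant. By (1.2), $\kappa^{k-1}(x_0)$ is a Gaussian volume form in the variable $u$ alone. The integral is therefore a non-zero multiple of $b$. Hence $b=0$.

Evaluate $b$ at $z(0)$. There $\kappa(\partial_\tau)=v_1\otimes v_2$, where $v_1\in\omega_{W_1,\infty}$ is the vector of Section 2 and $v_2\in\omega_{W_2,\infty}$ is a Gaussian. By Lemma 1.2, $T(\mathbb A)$ acts on $\omega_{W_1}\otimes\omega_{W_2}$ through the canonical splitting on the first factor. Taking $f'=f_1\otimes f_2$, we obtain
$$\Theta_{W_2}(v_2\otimes f_2)\int_{[T]}\eta(\nu(t))\,\Theta_{W_1}\big(t(v_1\otimes f_1)\big)\,dt=0 \tag{3.2}$$
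for all $f_1$, $f_2$ and all $\eta$ with $\eta^2=1$.

Two points remain to be checked before Proposition 2.1 is applied.

First, the spin covering restricts over $T$ to the squaring map. Since $y/\bar y$ is the square of $y/\sqrt{N_{L/F}(y)}$, the spinor norm on $T$ is the map $\nu$ of Section 2.

Second, $T^0_\infty\subset H^0_\infty$ acts by linear substitutions. Its compact factors therefore fix $v_1$. In isotropic coordinates $(p,q)$ on $U_1$, the component of $v_1$ at $w_0$ is a multiple of $(p+q)e^{-\pi(p^2+q^2)}$. The matrix coefficient $\langle tv_1,v_1\rangle$ is thus a positive multiple of
$$\int_{\mathbb R^2}(e^{\tau}p^2+e^{-\tau}q^2)\,e^{-\pi((1+e^{2\tau})p^2+(1+e^{-2\tau})q^2)}\,dp\,dq>0 ,$$
for the appropriate $\tau\in\mathbb R$.

Proposition 2.1 and Lemma 1.1 now contradict (3.2). This completes the proof of Theorem 3.1. ∎

# Part II. Homology of hyperbolic manifolds

## 4. Theta forms and totally real subspaces

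Let $G=SU(V)$ be a unitary group as in the Introduction, with hermitian form $h$, and let $X=\mathbb H^n_{\mathbb C}$. We regard $G$ as a group over $\mathbb Q$. We regard $V$ as a symplectic $\mathbb Q$-space, with form $\mathrm{Tr}_{E/\mathbb Q}(\delta h)$, where $\delta\in E^\times$ and $\bar\delta=-\delta$.

### 4.1. A closed form on the ball

We recall the construction of [8] and [5, Ch. VIII] in the form that we need.

A point $o\in X$ determines a decomposition $V_{w_0}=V_+\perp V_-$, with $V_-$ a negative line. The tangent space at $o$ is $\mathfrak p=\mathrm{Hom}(V_-,V_+)$. There is a complex structure $J$ on $V_{\mathbb R}$, compatible with the symplectic form, which equals $\pm i$ on $V_+$, on $V_-$ and on each $V_w$ with $w\neq w_0$. We choose the sign of $\delta$ so that $J=i$ on $V_+$. Then $J=-i$ on $V_-$.

The Fock space in $\omega_{V,\infty}$ is $\mathrm{Sym}(V_{\mathbb R},J)$. The stabilizer $K_o$ of $o$ acts on it by its natural action twisted by $\det_J^{1/2}$. For $(a,b)\in S(U(V_+)\times U(V_-))$ we have $\det_J=\det(a)\bar b=b^{-2}$, so the twist is $b^{-1}$. The inclusion of $V_+$ in degree one thus defines a $K_o$-equivariant map
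$$\Omega_o:\mathfrak p\to\omega_{V,\infty}.$$
It extends to a $G_\infty$-equivariant $1$-form $\Omega$ on $X$.

**Lemma 4.1.** *The form $\Omega$ is closed.*

*Proof.* The scalars of modulus one at $w_0$ commute with $G_\infty$. So $\Omega_o$ and $(d\Omega)_o$ take their values in the same eigenspace for these scalars in $\mathrm{Sym}(V_+\oplus\overline{V_-})$. As a $K_o$-module, this eigenspace is $\bigoplus_{j\geq1}\mathrm{Sym}^j\mathfrak p$.

The group $K_o$ maps onto $U(\mathfrak p)$. None of the representations $\mathrm{Sym}^j\mathfrak p$, $j\geq1$, occurs in
$$\Lambda^2\mathfrak p\oplus(\mathfrak p\otimes\bar{\mathfrak p})\oplus\Lambda^2\bar{\mathfrak p}.$$
Hence $d\Omega=0$. ∎

For $f\in\omega_{V,f}$, the form $\Theta(\Omega\otimes f)$ is therefore a closed $1$-form on $X$, invariant under a congruence subgroup of $G$.

### 4.2. Description of the group of a real cycle

Let $X_Y\subset X$ be a totally real subspace of dimension $k\geq2$. It is the hyperbolic space of a real subspace $U\subset V_{w_0}$, on which $h$ is real of signature $(k,1)$. Let $\mathfrak s=\mathfrak{so}(U)$. It acts on $U\otimes\mathbb C$, and by zero on the orthogonal complement of $U\otimes \mathbb C$ in $V_{\mathbb R}$.

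Let $\Lambda$ be a subgroup of an arithmetic subgroup $\Gamma_G\subset G(F)$, and suppose that $\Lambda$ acts cocompactly on $X_Y$. The field of definition of $\Lambda$ may be larger than $F$, as it may for the subspaces of real hyperbolic orbifolds studied in [1]. The following proposition allows for this.

**Proposition 4.2.** *There is an $E$-stable orthogonal decomposition $V=W\perp W_0$ with the following properties.*

1. *The symplectic $\mathbb Q$-space $W$ underlies an orthogonal datum $(F_1,D,W)$ of dimension $k$, with $F\subset F_1$ and $E\subset D$.*
2. *The completion of $W$ at the distinguished place of $F_1$ is $U\otimes\mathbb C$.*
3. *The group $H_W$, acting trivially on $W_0$, is contained in $G$. It is anisotropic, and its arithmetic subgroups are commensurable with $\Lambda$.*

*Proof.* Let $\mathfrak l$ be the Lie algebra of the Zariski closure of $\Lambda$ over $\mathbb Q$. The group $\Lambda$ normalizes $\mathfrak s$, so $\mathfrak l_{\mathbb R}\subset\mathfrak s\oplus\mathfrak c$, where the centralizer $\mathfrak c$ of $\mathfrak s$ is compact. By Borel's density theorem, $\mathfrak l_{\mathbb R}$ projects onto $\mathfrak s$. The algebra $\mathfrak s$ is simple and is not a subquotient of $\mathfrak c$, so $\mathfrak l_{\mathbb R}=\mathfrak s\oplus(\mathfrak l_{\mathbb R}\cap\mathfrak c)$. Thus $\mathfrak l$ is reductive, and it has a $\mathbb Q$-simple ideal $\mathfrak h$ with $\mathfrak s\subset\mathfrak h_{\mathbb R}$. Put
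$$W=\mathfrak hV,\qquad W_0=V^{\mathfrak h},\qquad D=\mathrm{End}_{\mathfrak h}(W),$$
where the endomorphisms are $\mathbb Q$-linear. Then $V=W\perp W_0$. The algebra $D$ contains $E$ and is stable under the adjoint involution.

Let $W''$ be an isotypic component of the $\mathfrak h$-module $W$. It is $E$-stable, and $\mathfrak h$ acts faithfully on it. So $\mathfrak s$ acts non-trivially on $W''_{\mathbb R}$, which must then contain the irreducible complex $\mathfrak s$-module $U\otimes\mathbb C$. There is therefore only one isotypic component, and $D$ is simple. Let $F_1$ be its centre.

The other simple factors of $\mathfrak h_{\mathbb R}$ act on $U\otimes\mathbb C$ by complex scalars, hence by zero. Thus $U\otimes\mathbb C=U\otimes\mathbb R^2$ is an isotypic component of $W_{\mathbb R}$. Its commutant $M_2(\mathbb R)$ is a simple factor of $D\otimes\mathbb R$. It follows that $D$ is a quaternion algebra over $F_1$, that $U\otimes\mathbb C$ is the completion of $W$ at a real place of $F_1$, and that $\dim_{F_1}W=2(k+1)$.

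On this factor $M_2(\mathbb R)$ the adjoint involution is the canonical one. Since $D$ embeds in the factor, the same is true on $D$. The symplectic form on $W$ is therefore the trace of an $F_1$-bilinear form. The elements of $F$ are self-adjoint, so $F\subset F_1$.

Let $w$ be any other infinite place of $F_1$. The space $W_w$ is $E$-stable, lies over a single place of $F$, and is orthogonal to $U\otimes\mathbb C$. So the symmetric form $\langle\delta x,y\rangle$ is definite on $W_w$. An operator that is self-adjoint for a definite form cannot have square $-1$. The elements of $F_{1,w}$ are self-adjoint, so $w$ is real. The pure quaternions anticommuting with $\delta$ are also self-adjoint, so $D_w$ is split. Finally, writing $W_w=U_w\otimes\mathbb R^2$, we see that $U_w$ is definite. We make it positive by choosing the sign of the form on $\mathbb R^2$. This proves 1 and 2.

The semisimple group $H_W$ commutes with $E$ and preserves the symplectic form, so it lies in $G$. The stabilizer of $X_Y$ in $\Gamma_G$ acts properly on $X_Y$. Its subgroups $\Lambda$ and $\Gamma_G\cap H_W(F_1)$ both act with finite covolume, so both have finite index in it. The second is therefore cocompact, which proves 3. ∎

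**Lemma 4.3.** *For a suitable choice of the bases in §1.2, the restriction of $\Omega$ to $X_Y=\mathbb H^k$ is $\kappa\otimes v_0$, where $v_0\in\omega_{W_0,\infty}$ is non-zero.*

*Proof.* Take $o\in X_Y$. The complex structure $J$ preserves $W_{0,\mathbb R}$ and each $W_w=U_w\otimes\mathbb R^2$. On $W_w$ it is the tensor product of a complex structure on $\mathbb R^2$ with the identity of $U_w$, or with the reflection in $o$ at the distinguished place.

Choose symplectic bases of the planes $\mathbb R^2$ adapted to these complex structures. The vacuum vector is then the tensor product of a vector of $\omega_{W_0,\infty}$ with the exponential in (1.2), evaluated at $z=o$.

A tangent vector to $X_Y$ at $o$ is a vector $\xi\in U$ orthogonal to $o$. By definition, $\Omega_o(\xi)$ is the image of the vacuum under the creation operator attached to $\xi$. This image is the vacuum multiplied by $c\,(x_{w_0},\xi)$, where $c\neq0$ does not depend on $\xi$. The identity therefore holds at $o$. Both sides are $SO^0(U)$-equivariant, so it holds on $X_Y$. ∎

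## 5. Proofs of Theorems 1 and 2

Theorem 1 for complex $Y$ was noted in the Introduction. It is therefore enough to prove Theorem 2.

If $M$ is real hyperbolic, we use (1.1) to embed its group in a unitary group, and its universal cover in a ball. The group $\Gamma$ preserves an $\mathcal O_E$-lattice, so it lies in an arithmetic subgroup of the unitary group. In every case, then, $\Lambda$ and $X_Y$ are as in §4.2.

Let $V=W\perp W_0$ be given by Proposition 4.2. Choose $f_1,\dots,f_k$ by Theorem 3.1, applied to $(F_1,D,W)$. By Lemma 1.1, choose $f_0$ with $\Theta_{W_0}(v_0\otimes f_0)=1$. The forms
$$\alpha_j=\Theta_V(\Omega\otimes f_j\otimes f_0),\qquad j=1,\dots,k,$$
are closed by Lemma 4.1. They are invariant under $\Gamma'=\Gamma\cap K$ for a suitable compact open subgroup $K$. So they define closed forms on the corresponding congruence cover $M'$ of $M$.

By Lemma 4.3, $\alpha_j$ restricts to $\theta(f_j)$ on $X_Y$. Hence $\alpha=\alpha_1\wedge\dots\wedge\alpha_k$ has non-zero mean on $X_Y$. An element of $\Lambda\cap K$ reversing the orientation of $X_Y$ would change the sign of this mean while preserving $\alpha$. No such element exists. The lift $Y'=(\Lambda\cap K)\backslash X_Y$ is therefore orientable, and
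$$\int_{Y'}\alpha_1\wedge\dots\wedge\alpha_k\neq0 .$$

The group $\Gamma'$ is finitely generated, so $H^1(M';\mathbb C)$ is spanned by integral classes. By multilinearity there are $a_1,\dots,a_k\in H^1(M';\mathbb Z)$ whose product is non-zero on $[Y']$. These classes define a map $M'\to(S^1)^k$ of non-zero degree on $Y'$. This proves Theorems 1 and 2, and Corollary 3. ∎

## 6. Proof of Theorem 4

We use a commensurator argument similar to that of Venkataramana [22]. Here $G$ and $X$ are again the group and the universal cover of $M$.

Let $\mathcal H$ be the space of harmonic $k$-forms on $X$ that are invariant under some congruence subgroup $G(F)\cap G^0_\infty\cap K$. Give it the $L^2$ product normalized by volume. The group $G(F)\cap G_\infty^0$ acts unitarily on $\mathcal H$. For $\alpha\in\mathcal H$, let $\ell(\alpha)$ be the mean of $\alpha$ on $X_Y$. Applying $\ell$ to the harmonic representative of the form of Section 5, we see that $\ell\neq0$.

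Suppose that the dimensions in Theorem 4 are bounded. The periods of $\alpha$ over the lifts of $Y$ are, up to volumes, the numbers $\ell(\gamma^*\alpha)$ with $\gamma\in\Gamma$. So the $\Gamma$-translates of $\ell$ span a finite-dimensional space. This space restricts injectively to the forms of some level $K$. It follows that $\ell$ is invariant under $\Gamma_0=\Gamma\cap K$.

Averaging over $\Gamma_0$ is the orthogonal projection of $\mathcal H$ onto the finite-dimensional space $\mathcal H^{\Gamma_0}$. Hence there is a unique $\beta\in\mathcal H$ such that
$$\ell(\alpha)=\langle\alpha,\beta\rangle\qquad(\alpha\in\mathcal H).$$

Let $B$ be the identity component of the Zariski closure of $\Lambda$ over $\mathbb Q$. The elements of $B(\mathbb Q)\cap B(\mathbb R)^0$ commensurate $\Gamma$ and preserve the oriented space $X_Y$. They therefore fix $\ell$, and so they fix $\beta$. They are dense in $B(\mathbb R)^0$, which contains $SO^0(k,1)$ by the proof of Proposition 4.2.

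The stabilizer of $\beta$ in the isometry group of $X$ thus has a non-zero Lie algebra. This algebra is normalized by the lattice $\Gamma_0$, so it is an ideal by Borel's density theorem. The Lie algebra of the isometry group is simple, and we conclude that $\beta$ is invariant under $G_\infty^0$.

On $\mathbb H^n$ there is no non-zero invariant form of degree $0<k<n$. On $\mathbb H^n_{\mathbb C}$ the invariant forms of positive degree are multiples of powers of the Kähler form, and they vanish on totally real subspaces. In both cases $\|\beta\|^2=\ell(\beta)=0$. This contradicts $\ell\neq0$. ∎
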